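\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}^*}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Log}{Log}

\title[Dequantization is an isotopy]{Phase tropical varieties of arbitrary codimension: dequantization is an isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Phase tropical variety, dequantization, coamoeba, hyperplane arrangement, planar polygon, Minkowski sum, ambient isotopy}

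\begin{document}

\begin{abstract}
Viro's dequantization degenerates a family of subvarieties of $(\C^*)^n$ to a phase tropical variety. We prove Viro's conjecture on this degeneration in every codimension: if the tropicalization is smooth, then the limit is a topological manifold, and the dequantization itself is an ambient isotopy. The topological type of the limit was previously known for hypersurfaces.

For a linear space, the limit is a complex built from the directions of the coordinates. The proof rests on a realization of this complex by a Minkowski sum of discs.
\end{abstract}

\maketitle

\section{Preliminaries and notation}\label{SecPrelim}

The \textit{direction} of a complex number $z\neq0$ is $\ph z=z/|z|$, and $\ph 0=0$. For $h>0$, the \textit{dequantization map} is
$$H_h(z)=|z|^h\,\ph z .$$
We apply $\ph$ and $H_h$ to vectors coordinatewise. The map $H_h$ commutes with monomial maps, so it is a homeomorphism of the torus $T=(\C^*)^n$ and of every smooth toric variety. Note that $H_1$ is the identity.

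Let $K$ be the field of germs of functions of a small positive parameter $t$ which is generated by the convergent complex power series and by all powers $t^a$, $a\in\R$. A non-zero $c\in K$ has the form $c_0t^{a}(1+O(t^\eta))$ with $c_0\in\C^*$ and $\eta>0$. We write $a=\val c$.

For $\omega\in\R^n$, the \textit{weight} of a term $cz^b$ is $\val c+b\cdot\omega$. The weight $\wt_\omega f$ of a Laurent polynomial is the least weight of its terms. Its \textit{initial form} $\ini_\omega f$ is the sum of $c_0z^b$ over the terms of least weight. The initial forms of the elements of an ideal $I\subset K[z_1^{\pm1},\dots,z_n^{\pm1}]$ generate its \textit{initial ideal} $\ini_\omega I$, see \cite{MS}.

A finite system of generators of $I$ defines a family of varieties $X_t\subset T$. Any two systems define the same $X_t$ for small $t$. In what follows, $t$ and $h$ are always related by
$$t=e^{-1/h}.$$

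\begin{dfn}
Put $X^h=H_h(X_t)$. The \textit{phase tropical variety} $X^0\subset T$ is the set of all limits of sequences $w^\nu\in X^{h_\nu}$ with $h_\nu\to0$.
\end{dfn}

\begin{dfn}
An ideal of $\C[z_1^{\pm1},\dots,z_n^{\pm1}]$ is \textit{linear} if it is generated by polynomials of degree at most one in some monomials $z^{a_1},\dots,z^{a_s}$ with linearly independent exponents. The unit ideal is linear. The ideal $I$ is \textit{locally linear} if $\ini_\omega I$ is linear for every $\omega\in\R^n$.
\end{dfn}

This is our non-singularity assumption. It holds for all varieties with smooth tropicalization, see Proposition \ref{PropSmooth}.

The limit $X^0$ appears in the work of Mikhalkin \cite{Mi} and Viro \cite{Vi}. Viro conjectured that in the non-singular case it is a topological manifold homeomorphic to $X_t$ and, in a stronger form, that the family $X^h$ is an isotopy; see \cite{Vi,ViTalk}. For hypersurfaces, the homeomorphism was established by Kerr and Zharkov \cite{KZ}; see also Kim and Nisse \cite{KN}. An isotopy was found by Caputo \cite{Ca} for a line in the plane. Zharkov \cite{Zh}, building on his work with Ruddat \cite{RZ}, found one for a hyperplane and indicated its extension to hypersurfaces. The isotopies of \cite{RZ,Zh} come from a comparison of cell decompositions, not from the family $X^h$. In higher codimension, the real part is described by Rau, Renaudineau and Shaw \cite{RRS}, and coamoebas of linear spaces are studied by Nisse and Sottile \cite{NS2}.

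We prove the stronger form in every codimension (Theorem \ref{MainThm}): \textit{for a locally linear ideal, the family $X^h$, $0\leq h\leq h_0$, is induced by an ambient isotopy of $T$, which extends to a toric compactification.} In particular, the complement of any essential complex hyperplane arrangement is homeomorphic to its phase tropical variety.

The plan of the proof resembles Panina's description of planar polygon spaces \cite{Pa}. She labels a polygon by the cyclic order of the directions of its edges, shows that polygons with a common label form a ball, and realizes the dual complex by Minkowski sums of segments. The same labels underlie \cite{KZ,RZ,Zh}, because a point of the hyperplane $\sum z_i=0$ is a closed polygon. A point of a general linear space is a system of edges with several closing conditions, and it can no longer be rearranged into one convex polygon. We therefore keep the directions themselves as the label (Section \ref{SecLabels}). The dual complex is then realized by a Minkowski sum of discs (Section \ref{SecDiscs}), which settles the linear case. Section \ref{SecIsotopy} reduces the general case to the linear one. Section \ref{SecRemarks} describes the resulting fibration over the tropical variety.

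We first collect some known facts.

\subsection*{Non-singular families}

A tropical variety is \textit{smooth} if all its multiplicities equal one and the star of each point is, in suitable integer coordinates, the Bergman fan of a matroid.

\begin{prop}\label{PropSmooth}
The ideal $I$ is locally linear in each of the following cases.
\begin{enumerate}
\item It is the ideal of a reduced equidimensional variety $X$, defined over the convergent Laurent series, whose tropicalization is smooth.
\item $I=(f_1,\dots,f_e)$, and for each $\omega$ the exponents of $\ini_\omega f_1,\dots,\ini_\omega f_e$ are the vertex sets of $e$ simplices with linearly independent direction spaces. (This holds if the valuations of the coefficients are generic.)
\end{enumerate}
\end{prop}

Proof. (1) This is known, compare \cite{KS}; we recall the argument. The Gr\"obner complex is rational, so it suffices to treat rational points $\omega$ of the tropical variety. After replacing $t$ by a root of $t$, the scheme $Y$ defined by $\ini_\omega I$ is the special fiber of a reduced equidimensional flat scheme of finite type over the ring of convergent power series. The tropicalization of $Y$ is the star of $\omega$. By \cite[Section 4]{KP}, the fundamental cycle of $Y$ is, in suitable monomial coordinates, a linear space with multiplicity one. Hironaka's lemma \cite[5.12.8]{EGA} says that such a special fiber is reduced if it is generically reduced and its reduction is normal. So $Y$ is this linear space.

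(2) If some $\ini_\omega f_j$ is a monomial, then $\ini_\omega I$ is the unit ideal. Otherwise substitute $t^\omega z$ for $z$ and divide each $f_j$ by a term of least weight. Now the $f_j$ have coefficients in the valuation ring, and their reductions form a regular sequence generating a linear ideal. Hence the scheme $f_1=\dots=f_e=0$ is flat along its special fiber, and the reductions generate $\ini_\omega I$. \qed

\subsection*{Topological submersions}

A map between subsets of $M\times\R$ and $M'\times\R$ is \textit{level-preserving} if it keeps the last coordinate. We need a special case of Siebenmann's theorem that a proper topological submersion is a bundle, in the version which respects subspaces.

\begin{thm}\label{ThmSieb}\cite[6.9, 6.10, 6.14]{Si}
Let $P$ be a closed $d$-manifold, and let $Z_1,\dots,Z_s$ be closed subsets of $P\times[0,h_0]$. Suppose that each point has a neighborhood with a level-preserving open embedding in $\R^d\times[0,h_0]$, under which each $Z_i$ corresponds to $Y_i\times[0,h_0]$, where $Y_i$ is a coordinate subspace or is empty. Then there is a continuous family of homeomorphisms $F_h$ of $P$, with $F_0=\mathrm{id}$, which takes the level $0$ of each $Z_i$ onto its level $h$.
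\end{thm}

\section{The complex $\KK(L)$}\label{SecLabels}

In this section and the next one, $L\subset\C^n$ is an arbitrary complex linear subspace. We put $L^h=H_h(L)$, and denote by $L^0\subset\C^n$ the set of limits of sequences $w^\nu\in L^{h_\nu}$ with $h_\nu\to0$.

\medskip
{\bf Labeling the points.} We think of the coordinates of $z\in L$ as edge vectors in the plane, and label $z$ by the list of directions $\ph z$. The points with a given label $\lambda$ form the set
$$L\cap\{(r_1\lambda_1,\dots,r_n\lambda_n):\ r_i>0\}.$$
It is a relatively open convex cone, and therefore an open ball.

Write $\mu\leq\lambda$ if $\mu_i\in\{0,\lambda_i\}$ for all $i$. For labels of points of $L$, this means that the first cone lies in the closure of the second one.

Labels vary continuously, and we have to include some of their limits. As for oriented and phased matroids \cite{Zi,AD}, define the \textit{composition} by
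$$(\lambda\circ\mu)_i=\begin{cases}\lambda_i,&\lambda_i\neq0,\\ \mu_i,&\lambda_i=0.\end{cases}$$
Thus $\ph z\circ\ph z'$ is the limit of $\ph(z+\varepsilon z')$ as $\varepsilon\to+0$.

\begin{dfn}
Let $\Lambda(L)$ be the set of all finite compositions $\ph z^1\circ\dots\circ\ph z^k$ with $z^j\in L$. The \textit{dual complex} $\KK(L)\subset\C^n$ is the union of the real convex cones spanned by the chains of the poset $\Lambda(L)$.
\end{dfn}

So $\KK(L)$ has a ray for each non-zero label and a cone for each chain, as in a barycentric subdivision. Unlike the complex of \cite{Pa}, it has a continuum of cells. We give it the topology induced from $\C^n$.

For $w\in\C^n$ and $r>0$, let $w^{[r]}$ have the entry $\ph w_i$ if $|w_i|\geq r$, and $0$ otherwise. The vectors $w^{[r]}$ form a chain, and $w=\int_0^\infty w^{[r]}dr$. If $w$ lies in the cone of a chain, then each non-zero $w^{[r]}$ belongs to that chain. Consequently,
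$$w\in\KK(L)\iff w^{[r]}\in\Lambda(L)\ \text{ for all } r>0 .$$

For a non-empty $E\subset[n]=\{1,\dots,n\}$, put $|w|_E=\max_{i\in E}|w_i|$.

\begin{dfn}
A \textit{witness} for $w$ on $E$ is a point $z\in L$ with $|z|_E>0$ such that
$$|w_i|=|w|_E\ \text{ and }\ \ph w_i=\ph z_i\qquad\text{whenever } i\in E,\ z_i\neq0 .$$
\end{dfn}

\begin{lemma}\label{LemWitness}
A point $w$ lies in $\KK(L)$ iff it has a witness on every $E$ with $|w|_E>0$.
\end{lemma}

Proof. Let $w\in\KK(L)$ and $r=|w|_E>0$. Write $w^{[r]}=\ph z^1\circ\dots\circ\ph z^k$. This vector does not vanish on $E$. The first $z^j$ with $|z^j|_E>0$ is a witness.

Conversely, assume that the witnesses exist, and fix $r>0$. Among all $\lambda\in\Lambda(L)$ with $\lambda\leq w^{[r]}$ (the zero label is one of them) take one with the largest support. Suppose that $\lambda\neq w^{[r]}$, and let $E=\{i:\lambda_i=0\}$. Then $|w|_E\geq r$. If $z$ is a witness on $E$, then $\lambda<\lambda\circ\ph z\leq w^{[r]}$, which contradicts the choice of $\lambda$. \qed

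\begin{lemma}\label{LemLimit}
$L^0\subset\KK(L)$.
\end{lemma}

Proof. Let $w=\lim H_{h_\nu}(z^\nu)$ with $z^\nu\in L$, and let $|w|_E>0$. Put $m_\nu=|z^\nu|_E$. Then $m_\nu^{h_\nu}\to|w|_E$. The image of $L$ in $\C^E$ is closed. So, along a subsequence, the restrictions of $z^\nu/m_\nu$ to $E$ converge to the restriction of some $z\in L$, and $|z|_E=1$.

If $i\in E$ and $z_i\neq0$, then $(|z_i^\nu|/m_\nu)^{h_\nu}\to1$. Hence $|w_i|=|w|_E$, and $\ph w_i=\lim\ph z_i^\nu=\ph z_i$. Thus $z$ is a witness. \qed

\begin{Ex}
Let $L=\{\sum z_i=0\}$ be the space of closed polygons. For a label without zeros, the cyclic order of its entries is the cyclically ordered partition used in \cite{Pa,KZ}. A non-zero $w$ lies in $\KK(L)$ iff the convex hull of its longest coordinates contains $0$. This is Viro's complex tropical hyperplane \cite{Vi}.
\end{Ex}

Proof. The condition says that there is a witness on $[n]$. A witness on a proper subset $E$ always exists, since $L$ projects onto $\C^E$. \qed

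\section{Realization of $\KK(L)$. A Minkowski sum of discs}\label{SecDiscs}

Let $\pi:\C^n\to L$ be the orthogonal projection for the Hermitian product $\langle w,z\rangle=\sum w_i\overline{z_i}$.

\begin{lemma}\label{LemStrict}
Let $w\in\KK(L)$, and let $w'\neq w$ be any point of $\C^n$ with $\pi w'=\pi w$. Put $E=\{i:w_i\neq w_i'\}$. Then $|w'|_E>|w|_E$.
\end{lemma}

Proof. Suppose that $|w'|_E\leq|w|_E=r$. Then $r>0$. For a witness $z$ for $w$ on $E$ we get
$$\re\langle w-w',z\rangle=\sum_{i\in E,\ z_i\neq0}|z_i|\,\Bigl(r-\re\bigl(w_i'\,\overline{\ph w_i}\bigr)\Bigr).$$
The sum is non-empty. In each summand, $w_i$ is a boundary point of the disc of radius $r$, and $w_i'$ is a different point of this disc. So each summand is positive. This is impossible, because $w-w'$ is orthogonal to $L$. \qed

\medskip
{\bf Remark.} In the language of approximation theory, the lemma says that $w$ is the \textit{strict Chebyshev minimum} of Rice \cite{Ri} on its fiber. Likewise, a point of $L^h$ minimizes the $\ell^{1+1/h}$-norm on its fiber. For a fixed real fiber, convergence of these minima to the strict one is a theorem of Descloux \cite{De}. The next theorem contains a complex version of it, uniform in the fiber.

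\begin{thm}\label{ThmLinear}
We have $L^0=\KK(L)$, and the map
$$\Pi:\ \mathcal L=\bigcup_{0\leq h\leq1}L^h\times\{h\}\ \longrightarrow\ L\times[0,1],\qquad \Pi(w,h)=(\pi w,h),$$
is a homeomorphism.
\end{thm}

Proof. By the definition of $L^0$, the set $\mathcal L$ is the closure of its part with $h>0$.

For $h>0$, the map $\pi\circ H_h:L\to L$ is the gradient of the function $\frac1{1+h}\sum|z_i|^{1+h}$ on $L$. This function is $C^1$, strictly convex, and of superlinear growth, so its gradient is bijective. Hence $\pi$ maps $L^h$ bijectively onto $L$.

Next, $\pi$ is injective on $\KK(L)$. Indeed, two points of $\KK(L)$ in one fiber would give two opposite strict inequalities in Lemma \ref{LemStrict}. By Lemma \ref{LemLimit}, the map $\Pi$ is injective.

If $w=H_h(z)$ and $0\neq z\in L$, then
$$\|\pi w\|_2\,\|z\|_2\ \geq\ \langle w,z\rangle=\sum|z_i|^{1+h}\ \geq\ \|w\|_\infty\|z\|_\infty .$$
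Therefore $\|w\|_\infty\leq\sqrt n\,\|\pi w\|_2$. By continuity this holds on the whole closed set $\mathcal L$, so $\Pi$ is proper. Its image is thus closed, and it contains $L\times(0,1]$. So $\Pi$ is a proper continuous bijection, that is, a homeomorphism.

Finally, $\pi$ is injective on $\KK(L)$ and maps its subset $L^0$ onto $L$. Hence the two sets coincide. \qed

\begin{cor}
Let $\mathbb D\subset\C$ be the closed unit disc, and let $e_i$ be the standard basis of $\C^n$. Then $\pi$ maps $\KK(L)\cap\mathbb D^n$ homeomorphically onto the Minkowski sum
$$\mathcal D=\mathbb D\,\pi e_1+\dots+\mathbb D\,\pi e_n .$$
The union of the simplices spanned by the chains of non-zero labels is mapped onto the boundary of $\mathcal D$ in $L$. So this union is a sphere of dimension $2\dim_\C L-1$.
\end{cor}

Proof. The body $\mathcal D=\pi(\mathbb D^n)$ is the unit ball of the quotient of the norm $\|\cdot\|_\infty$. By Lemma \ref{LemStrict}, a point $w\in\KK(L)$ minimizes $\|\cdot\|_\infty$ on its fiber, so the quotient norm of $\pi w$ equals $\|w\|_\infty$. The union of the simplices is the part of $\KK(L)$ where $\|w\|_\infty=1$. \qed

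\medskip
The real prototype of this statement is the labeling of the faces of a zonotope by sign vectors \cite{Zi}.

\begin{cor}\label{CorProj}
There is a continuous family $G_h$, $0\leq h\leq1$, of homeomorphisms of $\C\PP^{n-1}$ such that $G_h(\PP(L))=\PP(L^h)$.
\end{cor}

Proof. Let $\gamma_h:L\to L^h$ be the inverse of $\pi$. By Theorem \ref{ThmLinear}, it is jointly continuous in $h$ and the argument. Put
$$G_h(x)=x-\pi x+\gamma_h(\pi x),\qquad x\in\C^n.$$
Since $\pi\circ G_h=\pi$, the inverse map is $x\mapsto x+\pi x-\gamma_h(\pi x)$. Clearly $G_h(L)=L^h$. Each $L^h$ is invariant under multiplication by complex scalars. So $\gamma_h$ and $G_h$ commute with scalars, and $G_h$ descends to the projective space. \qed

\section{The isotopy}\label{SecIsotopy}

Let $I$ be a locally linear ideal. We first choose a compactification of $T$. Then we show that near each of its points the family $X^h$ looks like the family of Corollary \ref{CorProj}.

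\subsection*{The compactification}

We use the following observation: \textit{if the initial forms of $p_1,\dots,p_s$ are linearly independent over $\C$, then for $c_i\in K$}
\begin{equation}\label{EqNoCancel}
\wt_\omega\Bigl(\sum c_ip_i\Bigr)=\min_i\wt_\omega(c_ip_i),\qquad
\ini_\omega\Bigl(\sum c_ip_i\Bigr)\in\sum\C\,\ini_\omega p_i .
\end{equation}
Indeed, the terms of least weight cannot cancel.

Let $V_D$ be the $K$-space of ordinary polynomials of degree at most $D$ lying in $I$, and let $\ini_\omega V_D$ be the $\C$-span of their initial forms. The Pl\"ucker coordinates $\Delta_B$ of $V_D$ are indexed by sets $B$ consisting of $\dim V_D$ exponents. For $\Delta_B\neq0$ put
$$\psi_B(\omega)=\val\Delta_B+\omega\cdot\sum_{a\in B}a .$$
Each such $B$ gives the echelon basis of $V_D$,
\begin{equation}\label{EqEchelon}
p_a=z^a+\sum_{b\notin B}\pm\frac{\Delta_{B\cup b\setminus a}}{\Delta_B}\,z^b,\qquad a\in B .
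\end{equation}
If $B$ minimizes $\psi_B(\omega)$, then $z^a$ is a term of least weight in $p_a$. So the forms $\ini_\omega p_a$ are independent, and by (\ref{EqNoCancel}) they are a basis of $\ini_\omega V_D$. In particular, $\dim_\C\ini_\omega V_D=\dim_KV_D$ for all $D$ and $\omega$.

The homogenization of $I$ has a finite universal Gr\"obner basis \cite[Section 2.5]{MS}. Hence we can fix $D$ with the following property:
\begin{itemize}
\item[$(*)$] for all $\omega$ and all $D'\geq D$, the space $\ini_\omega V_{D'}$ is spanned by the products of $\ini_\omega V_D$ with monomials of degree at most $D'-D$.
\end{itemize}
From now on the functions $\psi_B$ refer to this $D$.

\begin{dfn}
A smooth complete toric variety $P\supset T$ is \textit{adapted} to $I$ if, on each cone of its fan, the linear part of each difference $\psi_B-\psi_{B'}$ is either non-negative or non-positive.
\end{dfn}

Only finitely many rational hyperplanes are involved, so every complete rational fan has an adapted subdivision. We fix an adapted $P$.

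\subsection*{Equations near a point}

Take a point $p\in P$. Choose monomial coordinates $(y_1,\dots,y_k,x_1,\dots,x_m)$, $k+m=n$, on a toric chart $\C^k\times(\C^*)^m$ in which $p=(0,w)$. The case $p\in T$ is $k=0$. We write weights as $\omega=(u,v)\in\R^k\times\R^m$. The cone of the chart is $\{u\geq0,\ v=0\}$.

Substituting $t^vx$ for $x$ multiplies all the sets $X^h$ by one constant element $(1,e^v)$ of $T$. It does not change the collection of initial ideals, the property $(*)$, or the linear parts of the $\psi_B$. So we assume that $|w_1|=\dots=|w_m|=1$.

We say that $u$ is \textit{large} if all its coordinates are sufficiently large.

\begin{dfn}
A term $cy^\alpha x^\beta$ is \textit{small} if its weight $\val c+\alpha\cdot u$ at $(u,0)$ is positive for all large $u$. Equivalently, $\alpha\geq0$, and either $\alpha\neq0$ or $\val c>0$. A Laurent polynomial is \textit{small} if all its terms are small.
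\end{dfn}

Small polynomials form a module over $\C[x^{\pm1}]$.

\begin{lemma}\label{LemGenerators}
There are finitely many generators $g_a$ of $I$ and polynomials $\bar g_a\in\C[x^{\pm1}]$ such that:
\begin{enumerate}
\item the differences $g_a-\bar g_a$ are small;
\item the $\bar g_a$ generate $\ini_{(u,0)}I$ for large $u$;
\item every small element of $I$ equals $\sum s_ag_a$ with small $s_a$.
\end{enumerate}
\end{lemma}

Proof. Since $P$ is adapted, each function $(\psi_B-\psi_{B'})(u,0)$ is constant, or tends to $+\infty$, or tends to $-\infty$, as $\min u_i\to\infty$. Therefore one and the same $B$ minimizes $\psi_B(u,0)$ for all large $u$. Take the basis (\ref{EqEchelon}) for this $B$, and put $g_a=z^{-a}p_a$.

The polynomial $g_a$ has the term $1$, and all its terms have non-negative weight for all large $u$. So each term is either small or of the form $cx^\beta$ with $\val c=0$. A term of the second kind differs from $c_0x^\beta$ by a small term. Hence $\bar g_a=\ini_{(u,0)}g_a$ is the same for all large $u$, lies in $\C[x^{\pm1}]$, and satisfies (1).

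For $D'\geq D$, the property $(*)$ allows us to choose products $z^bp_a\in V_{D'}$ whose initial forms are a basis of $\ini_{(u,0)}V_{D'}$. By (\ref{EqNoCancel}) and the equality of dimensions, these products are a basis of $V_{D'}$. Every $g\in I$ is a monomial multiple of an element of some $V_{D'}$. Thus
$$g=\sum_i c_iz^{b_i}g_{a_i},$$
where the polynomials $z^{b_i}\bar g_{a_i}$ are linearly independent over $\C$. In particular, the $g_a$ generate $I$.

Now apply (\ref{EqNoCancel}) to this sum, for all large $u$. Its second part gives (2). Its first part gives $\wt_{(u,0)}(c_iz^{b_i})\geq\wt_{(u,0)}g$. So if $g$ is small, then all the terms $c_iz^{b_i}$ are small, which is (3). \qed

\begin{lemma}\label{LemForms}
Let $J\subset\C[x^{\pm1}]$ be the ideal generated by the $\bar g_a$. Either $J$ is the unit ideal, or there are monomials $\xi_1,\dots,\xi_m$ in $x$ with linearly independent exponents such that $J=(\ell_1,\dots,\ell_e)$, where
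$$\ell_j=\xi_j+(\text{an affine function of }\xi_{e+1},\dots,\xi_m).$$
\end{lemma}

Proof. The ideal $J'$ generated by $J$ in $\C[y^{\pm1},x^{\pm1}]$ is an initial ideal of $I$, so it is linear. Thus it is generated by linear combinations of monomials $z^{a_0}=1,z^{a_1},\dots,z^{a_s}$ with affinely independent exponents. Split these monomials into blocks according to their multidegree in $y$. The ideal $J'$ is homogeneous for this multidegree, so we may assume that each generator involves only one block.

Choose a monomial in each block and divide the generators of that block by it. The new generators have degree at most one in the ratios of the other monomials to the chosen ones. These ratios do not involve $y$, and their exponents are linearly independent. Setting $y=1$ shows that the new generators generate $J$. It remains to complete the list of ratios to $m$ independent monomials and to apply Gaussian elimination. \qed

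\subsection*{The local model}

Let $\mathcal X$ be the closure in $P\times[0,\infty)$ of the union of the sets $X^h\times\{h\}$ over small $h>0$.

\begin{lemma}\label{LemLocal}
There are a neighborhood $U$ of $p$ and a number $h_1>0$ for which one of the following holds.
\begin{enumerate}
\item The set $\mathcal X$ does not meet $U\times[0,h_1)$.
\item There are a linear subspace $L\subset\C^{m+1}$ and a level-preserving open embedding
$$\Theta:\ U\times[0,h_1)\ \longrightarrow\ \C^k\times\C\PP^m\times[0,h_1)$$
which keeps the coordinates $y$, and under which $\mathcal X$ is the preimage of $\C^k\times\PP(L)\times[0,h_1)$.
\end{enumerate}
\end{lemma}

Proof. {\bf Step 1. The neighborhood.} For a large $R$ and a small $\delta>0$ put
$$U=\bigl\{|y_i|<e^{-R},\quad e^{-\delta}<|x_j|<e^{\delta},\quad|\arg(x_j/w_j)|<\delta\bigr\}.$$
Then
$$\Omega_h:=H_h^{-1}(U)=\bigl\{|y_i|<t^{R},\quad t^{\delta}<|x_j|<t^{-\delta},\quad|\arg(x_j/w_j)|<\delta\bigr\}.$$
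On $\Omega_h$, a term $cy^\alpha x^\beta$ with $\alpha\geq0$ is $O(t^{\val c+R\|\alpha\|_1-\delta\|\beta\|_1})$. So, given finitely many small polynomials, we can choose $R$, $\delta$ and $\eta>0$ such that all of them are $O(t^\eta)$ uniformly on $\Omega_h$.

If $J$ is the unit ideal, write $1=\sum q_a\bar g_a$ with $q_a\in\C[x^{\pm1}]$. The element $\sum q_ag_a$ of $I$ differs from $1$ by a small polynomial. For suitable $R,\delta$ and small $t$ it has no zeros on $\Omega_h$, and (1) holds. So assume that $J=(\ell_1,\dots,\ell_e)$, as in Lemma \ref{LemForms}.

\smallskip
{\bf Step 2. Reduction to $e$ equations.} Write
$$\ell_j=\sum_aq_{ja}\bar g_a,\qquad \bar g_a=\sum_jr_{aj}\ell_j,\qquad q_{ja},r_{aj}\in\C[x^{\pm1}],$$
and put $f_j=\sum_aq_{ja}g_a\in I$. Then $f_j=\ell_j+s_j$ with small $s_j$. The element $g_a-\sum_jr_{aj}f_j$ of $I$ is small as well. By Lemma \ref{LemGenerators}(3),
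\begin{equation}\label{EqNakayama}
g_a-\sum_jr_{aj}f_j=\sum_bs_{ab}\,g_b
\end{equation}
with small $s_{ab}$. We choose $R$ and $\delta$, as in Step 1, for the small polynomials
$$s_{ab},\qquad s_j/\xi_j,\qquad x_i\frac{\partial}{\partial x_i}(s_j/\xi_j).$$
For small $t$, the matrix $(s_{ab})$ has norm less than one on $\Omega_h$. By (\ref{EqNakayama}), all the $g_a$ vanish at any point of $\Omega_h$ where all the $f_j$ vanish. The converse is clear. Thus
\begin{equation}\label{EqLocal}
X_t\cap\Omega_h=\{f_1=\dots=f_e=0\}\cap\Omega_h\cap T .
\end{equation}

\smallskip
{\bf Step 3. Straightening the equations.} Define $\Phi_h:\Omega_h\to\C^k\times(\C^*)^m$ by
$$\Phi_h(y,x)=(y,\ \xi_1+s_1,\dots,\xi_e+s_e,\ \xi_{e+1},\dots,\xi_m).$$
We claim that $\Phi_h$ is injective for small $t$.

Fix branches of $\log x_j$ on $\Omega_h$, the same for all $h$. The vector $\sigma=(\log\xi_1,\dots,\log\xi_m)$ is an invertible linear function of $\log x$, so it ranges over a convex open set. After decreasing $\delta$, the imaginary part of each $\sigma_j$ ranges over an interval of length less than one.

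In logarithmic coordinates, $\Phi_h$ is $(y,\sigma)\mapsto(y,\sigma+\rho(y,\sigma))$. Here $\rho_j=\log(1+s_j/\xi_j)$ for $j\leq e$, and $\rho_j=0$ otherwise. Both $\rho$ and $\partial\rho/\partial\sigma$ are $O(t^\eta)$. By convexity, $\rho(y,\cdot)$ has Lipschitz constant less than one for small $t$, so the map is injective. It stays injective after exponentiation, because the imaginary parts vary by less than $2\pi$. This proves the claim.

Let $A\subset\C^m$ be the affine subspace $\ell_1=\dots=\ell_e=0$, where the $\xi_j$ are now regarded as coordinates. Since $\ell_j\circ\Phi_h=f_j$, the equality (\ref{EqLocal}) becomes
\begin{equation}\label{EqStraight}
X_t\cap\Omega_h=\Phi_h^{-1}\bigl((\C^*)^k\times A\bigr).
\end{equation}

\smallskip
{\bf Step 4. Passing to the limit.} Put
$$\Psi_h=H_h\circ\Phi_h\circ H_h^{-1}:\ U\to\C^k\times(\C^*)^m,\qquad \Psi_0(y,x)=(y,\xi(x)).$$
The map $\Psi_0$ is injective on $U$ by the choice of $\delta$. Since $H_h$ is multiplicative, $\Psi_h$ keeps $y$, and its other coordinates differ from those of $\Psi_0$ by factors $H_h(1+O(t^\eta))$. These factors tend to $1$ uniformly on $U$.

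Hence, for a small $h_1<1$, the map $\Psi(q,h)=(\Psi_h(q),h)$ is continuous and injective on $U\times[0,h_1)$. It is an open embedding by invariance of domain (extend it to $h<0$ by $\Psi_0$).

Let $L\subset\C^{m+1}$ be the span of $A\times\{1\}$, and regard $(\C^*)^m$ as a subset of $\C\PP^m$. By (\ref{EqStraight}), for $h>0$ we have
$$X^h\cap U=\Psi_h^{-1}\bigl((\C^*)^k\times\PP(L^h)\bigr).$$
Let $\Theta$ be $\Psi$ followed by the homeomorphism $(y,q,h)\mapsto(y,G_h^{-1}(q),h)$, with $G_h$ from Corollary \ref{CorProj}. Then the union of the sets $(X^h\cap U)\times\{h\}$, $0<h<h_1$, is the preimage of $(\C^*)^k\times\PP(L)\times(0,h_1)$. Taking preimages under an open embedding commutes with taking closures. This gives (2). \qed

\begin{thm}\label{MainThm}
Let $I$ be a locally linear ideal, and let $P$ be an adapted toric variety. There are $h_0>0$ and a continuous family $F_h$, $0\leq h\leq h_0$, of homeomorphisms of $P$ such that:
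\begin{enumerate}
\item $F_0=\mathrm{id}$, and each $F_h$ preserves every torus orbit;
\item $F_h(X^0)=X^h$ for all $h$.
\end{enumerate}
The set $X^0\subset T$ and its closure in $P$ are locally flat topological submanifolds. For small $t$, they are ambient isotopic to $X_t$ and to its closure, respectively.
\end{thm}

Proof. Cover the compact space $P$ by finitely many neighborhoods from Lemma \ref{LemLocal}, and take $h_0>0$ less than all their numbers $h_1$. In $P\times[0,h_0]$ consider the closed set $\mathcal X$ and the products of the toric divisors with $[0,h_0]$.

The embeddings $\Theta$ turn these sets into the constant families $\C^k\times\PP(L)$ and $\{y_i=0\}$. In suitable affine charts of $\C\PP^m$, these are coordinate subspaces or are empty. In case (1) of the lemma the toric chart itself has this property. So Theorem \ref{ThmSieb} applies and gives a family $F_h$.

Each $F_h$ preserves every toric divisor, and hence every orbit. The level $h$ of $\mathcal X$ meets $T$ exactly in $X^h$; for $h=0$ this is the definition of $X^0$. This proves (1) and (2).

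The local models show that the level $0$ of $\mathcal X$ is a locally flat submanifold in which $X^0$ is dense. Finally, the homeomorphism $H_h^{-1}\circ F_h$ takes $X^0$ to $X_t$, and it is isotopic to the identity through homeomorphisms preserving the orbits. \qed

\medskip
By Proposition \ref{PropSmooth}, the theorem applies to all varieties with smooth tropicalization, and to complete intersections with generic valuations of the coefficients. No unimodularity is needed in the second case.

\begin{Ex}
The complement of an essential arrangement of $n+1$ hyperplanes in a projective space is $\PP(L)\cap T$ for some $L\subset\C^{n+1}$. Its tropicalization is a Bergman fan. By Theorems \ref{ThmLinear} and \ref{MainThm}, the complement is ambient isotopic in $T$ to $\PP(\KK(L))\cap T$. This covers, for instance, the moduli spaces of smooth rational curves with marked points.
\end{Ex}

\section{Concluding remarks}\label{SecRemarks}

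\subsection*{The fibration over the tropical variety}

Let $Y_\omega\subset T$ be the zero set of $\ini_\omega I$. The tropical variety consists of those $\omega$ for which $Y_\omega\neq\emptyset$, and $\ph Y_\omega$ is the \textit{coamoeba} of $Y_\omega$. Our definition of $X^0$ agrees with the description by coamoebas used in \cite{KZ}; compare also \cite{NS1}.

\begin{prop}
For a locally linear ideal,
$$X^0=\bigcup_{\omega\in\R^n}e^{-\omega}\cdot\overline{\ph Y_\omega}.$$
\end{prop}

Proof. After a translation as in Section \ref{SecIsotopy}, it suffices to consider a point $w$ of the compact torus $(S^1)^n$. Use the proof of Lemma \ref{LemLocal} with $k=0$. If $J$ is the unit ideal, then $w$ belongs to neither side.

Otherwise $Y_0=\xi^{-1}(A)$, and $w\in X^0$ iff $\xi(w)$ is a limit of points of $H_h(A\cap T)$ as $h\to0$. For a point of the compact torus, this means that it lies in the closure of $\ph(A\cap T)$. The monomial map $\xi$ is bijective on $\R_{>0}^n$ and is a finite covering on $(S^1)^n$. So the last condition is equivalent to $w\in\overline{\ph Y_0}$. \qed

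\medskip
Let $\Log z=(\log|z_1|,\dots,\log|z_n|)$. By the proposition, the torus fibration
$$-\Log\circ F_h^{-1}\circ H_h:\ T\to\R^n$$
maps $X_t$ exactly onto the tropical variety, and the fiber of $X_t$ over $\omega$ is homeomorphic to the closed coamoeba of $Y_\omega$. This fibration is a deformation of $-\Log$. For a hyperplane, deformations of this kind were constructed in \cite{RZ,Zh}.

\subsection*{The role of linearity}

It is not enough to assume that $X_t$ and all the $Y_\omega$ are smooth. This holds for the ideal generated by $(z-1)(z-2)$, but here $X^h=\{1,2^h\}$ and $X^0=\{1\}$.

\subsection*{Regularity}

The isotopy of Corollary \ref{CorProj} is given by a formula, but it may move the coordinate hyperplanes. The isotopy of Theorem \ref{MainThm} preserves the toric divisors, but it is obtained from an existence theorem and is only shown to be continuous.

\begin{thebibliography}{99}

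\bibitem{AD} L. Anderson and E. Delucchi, Foundations for a theory of complex matroids. Discrete Comput. Geom., 48 (2012), 807--846.

\bibitem{Ca} R. Caputo, The isotopy problem for the phase tropical line. arXiv:1705.05664.

\bibitem{De} J. Descloux, Approximations in $L^p$ and Chebyshev approximations. J. Soc. Indust. Appl. Math., 11 (1963), 1017--1026.

\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie. Publ. Math. IH\'ES, 24 (1965).

\bibitem{KP} E. Katz and S. Payne, Realization spaces for tropical fans. In: Combinatorial aspects of commutative algebra and algebraic geometry, Abel Symp. 6, Springer, 2011, 73--88.

\bibitem{KS} E. Katz and A. Stapledon, Tropical geometry and the motivic nearby fiber. Compos. Math., 148 (2012), 269--294.

\bibitem{KZ} G. Kerr and I. Zharkov, Phase tropical hypersurfaces. Geom. Topol., 22 (2018), 3287--3320.

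\bibitem{KN} Y. R. Kim and M. Nisse, A natural topological manifold structure of phase tropical hypersurfaces. J. Korean Math. Soc., 58 (2021), 451--471.

\bibitem{MS} D. Maclagan and B. Sturmfels, Introduction to tropical geometry. Graduate Studies in Mathematics 161, AMS, 2015.

\bibitem{Mi} G. Mikhalkin, Decomposition into pairs-of-pants for complex algebraic hypersurfaces. Topology, 43 (2004), 1035--1065.

\bibitem{NS1} M. Nisse and F. Sottile, Non-Archimedean coamoebae. arXiv:1110.1033.

\bibitem{NS2} M. Nisse and F. Sottile, Phase limit sets of linear spaces and discriminants. arXiv:2411.19018.

\bibitem{Pa} G. Panina, Moduli space of a planar polygonal linkage: a combinatorial description. arXiv:1209.3241.

\bibitem{RRS} J. Rau, A. Renaudineau, and K. Shaw, Real phase structures on tropical varieties and patchworks in higher codimension. Int. Math. Res. Not., 2025, no. 20, rnaf312.

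\bibitem{Ri} J. R. Rice, Tchebycheff approximation in a compact metric space. Bull. Amer. Math. Soc., 68 (1962), 405--410.

\bibitem{RZ} H. Ruddat and I. Zharkov, Tailoring a pair of pants. arXiv:2001.08267.

\bibitem{Si} L. C. Siebenmann, Deformation of homeomorphisms on stratified sets. Comment. Math. Helv., 47 (1972), 123--163.

\bibitem{Vi} O. Viro, On basic concepts of tropical geometry. Proc. Steklov Inst. Math., 273 (2011), 252--282.

\bibitem{ViTalk} O. Viro, Tropical geometries and multifields. Lecture slides, April 15, 2010.

\bibitem{Zh} I. Zharkov, Tailoring a pair of pants: the phase tropical version. arXiv:2005.07492.

\bibitem{Zi} G. M. Ziegler, Lectures on polytopes. Springer, 1995.

\end{thebibliography}
\end{document}
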